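\documentclass[a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mainprop}[main]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\E}{\mathbb E}\newcommand{\G}{\mathbb G}
\newcommand{\g}{\mathfrak g}\newcommand{\W}{\overline W}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}

\title{From Directional Gowers Norms to Simplicial Nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

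\begin{document}
\maketitle

\begin{abstract}
We prove an inverse theorem for the directional Gowers norm along any number of
subgroups in general position, uniformly over all finite abelian groups.
A bounded function has large norm precisely if it correlates with an exact solution of
the associated difference equation on an intersection of invariant sets.

The theorem follows from an inverse theorem for box norms of functions invariant under
a free action of an arbitrary finite group. Its obstructions are simplicial maps from the
nerve of a subgroup to a simplicial nilmanifold. Already for four directions they cannot
be replaced by nilsequences of bounded degree.
\end{abstract}

\section{Introduction}

The Gowers norms now have an inverse theorem in terms of nilsequences on every finite
abelian group \cite{CGS}. For their directional versions, whose inverse problem was put
forward by Austin \cite{Aus1}, only special cases are known.
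Given subgroups $U_0,\dots,U_n$ of a finite abelian group $Z$, the norm in question is
\[
 \|f\|_{U_0,\dots,U_n}^{2^{n+1}}=\E_{x\in Z,\,h_i\in U_i}\,\Delta_{h_0}\cdots\Delta_{h_n}f(x),
 \qquad \Delta_hf(x)=f(x+h)\overline{f(x)}.
\]
The problem is elementary if the sum of the $U_i$ is direct. The next case is that of
\emph{general position}, where any $n$ of the subgroups have direct sum, as for the
coordinate axes and the diagonal of $G^n$. Here an inverse theorem was obtained only
recently, for $n=2$ and $G=\F_p^d$ or $G$ cyclic, see \cite{Zie1,Zie2}.
We settle the case of general position for all $n$ and all $Z$.
Write $\T=\R/\Z$ and $e(t)=e^{2\pi it}$.

\begin{main}\label{A}
For $n\ge2$ and $\varepsilon>0$ there is $c>0$ with the following property.
If $U_0,\dots,U_n\le Z$ are in general position, $|f|\le1$ and
$\|f\|_{U_0,\dots,U_n}\ge\varepsilon$, then there are $U_i$-invariant sets $S_i\subset Z$ and a function
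$\phi\colon S=S_0\cap\dots\cap S_n\to\T$ such that
\begin{enumerate}[(i)]
\item $\sum_{\omega\in\{0,1\}^{n+1}}(-1)^{|\omega|}\phi(x+\omega\cdot h)=0$ whenever $h_i\in U_i$
 and all points $x+\omega\cdot h$ lie in $S$,
\item $|\E_{x\in Z}\,f(x)1_S(x)e(\phi(x))|\ge c$.
\end{enumerate}
Conversely, (i) and (ii) imply $\|f\|_{U_0,\dots,U_n}\ge c^{2^{n+1}}$.
\end{main}

\subsection{A short outline of the proof}

Pull $f$ back to $U_0\times\dots\times U_n$. The norm becomes the usual box norm $\|\cdot\|_\square$,
and the function becomes invariant under the group of relations $\sum u_i=0$.
General position means that this group acts freely on each factor.
We solve the resulting problem for all finite groups, using the following objects.

\begin{definition}
Let $\Lambda$ be a simplicial group with $\pi_0\Lambda=1$ whose terms are finitely generated,
torsion-free and nilpotent of bounded class. Let $\G$ be its termwise real Mal'cev completion,
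with Lie algebra $\g$. We call $N=\G/\Lambda$ a \emph{simplicial nilmanifold}.
It has \emph{height at most $n$} if the Moore complex of $\g$ vanishes in degrees above $n$.
\end{definition}

We write $d_iv$ for the tuple $v$ without its $i$-th entry, and $BH$ for the nerve of a
group $H$, whose set of $m$-simplices is $H^{m+1}/H$.

\begin{main}\label{B}
For $n\ge1$ and $\varepsilon>0$ there are $c>0$ and a finite list of pairs $(N,F)$, with $N$ a
simplicial nilmanifold of height at most $n$ and $F\colon N_n\to\mathbb C$ continuous, such that
the following holds. Let a finite group $G$ act freely on finite sets $V_0,\dots,V_n$, and let
$f$ be a $G$-invariant function on $\prod V_i$ with $|f|\le1$ and $\|f\|_\square\ge\varepsilon$. Then
\[
 \Big|\E_v\,f(v)\,F\big(\Phi(t_0v_0,\dots,t_nv_n)\big)\prod_{i=0}^n b_i(d_iv)\Big|\ge c
\]
for a pair $(N,F)$ in the list, a subgroup $H$ of index at most $1/c$, a simplicial map
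$\Phi\colon BH\to N$, $H$-equivariant maps $t_i\colon V_i\to H$ and $H$-invariant functions $|b_i|\le1$.
Conversely, such a correlation bounds $\|f\|_\square$ from below in terms of $c$, $N$ and $F$.
\end{main}

The space $N$ is built as a Postnikov tower, one homotopy group at a time.
In an ultraproduct, invariant functions on simplices satisfy a measure-theoretic Kan condition
(Lemma~\ref{horn}). This forces their structured parts to be spanned by functions $e(\phi)$
for which the coboundary $\delta\phi$ is determined by faces of lower dimension
(Proposition~\ref{span}). Such a coboundary is close to a Borel cocycle on the previous stage
(Lemma~\ref{small}). Curtis's connectivity theorem then turns the extension by this cocycle
into a simplicial nilmanifold (Proposition~\ref{realize}).
Theorem~\ref{A} follows by writing $\Phi$ in logarithmic coordinates.

\subsubsection*{An obstruction that is not a nilsequence}

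Let $G=\F_p^d$ and $Z=G^4/G$, and let $U_0,\dots,U_3$ be the images of the four factors.
Put $x=g_1-g_0$, $y=g_2-g_1$, $z=g_3-g_2$, with coordinates in $\{0,\dots,p-1\}$, and
\[
 \Omega(g_0,\dots,g_3)=\frac1p\sum_{l=1}^d x_l\Big\lfloor\frac{y_l+z_l}p\Big\rfloor\in\T .
\]
This is a sum of standard generators of $H^3(\Z/p;\T)$, in analogy with the examples of \cite{Aus1}.
The cocycle identity shows that $e(\Omega)$ has directional norm $1$.

\begin{mainprop}\label{C}
Let $p$ be an odd prime and $s<p$. Then $\|e(\Omega)b_0b_1b_2b_3\|_{U^{s+1}(Z)}\to0$ as $d\to\infty$,
uniformly over all $U_i$-invariant functions $|b_i|\le1$.
\end{mainprop}

Correlation with a nilsequence of degree $s$ and bounded complexity forces a large $U^{s+1}$ norm.
So for no fixed $s$ do such nilsequences, multiplied by invariant functions, give an inverse
theorem valid in all groups.

\subsection{Classical vs.\ Directional Inverse Theory}

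For the Gowers norms, the obstructions are polynomial phases on $\F_p^d$ \cite{TZ} and
nilsequences on the integers \cite{GTZ}. On general groups they are morphisms to compact
nilspaces \cite{CS}, which embed in nilmanifolds \cite{CGS}.
Theorem~\ref{B} is the counterpart of the last two results, with simplices in place of cubes.

On the directional side, Austin \cite{Aus1,Aus2} described the functions of norm $1$ or nearly $1$
for arbitrary subgroups and found the connection with group cohomology.
He also proved a structure theorem for three directions in $\Z^2$-systems, after passing to an
extension \cite{Aus3}. Mili\'cevi\'c \cite{Mil} treated, over $\F_p$, the summands of a direct sum
together with copies of the whole space.

The closest work concerns three lines in $G^2$, whose norm controls squares.
For $G=\F_p^d$ the obstructions are $a(x)b(y)c(x+y)e(B(x,y))$ with $B$ bilinear.
According to \cite{Zie2}, this was first proved by the language model Astra, prompted by Leng.
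Ziegler gave an ergodic proof \cite{Zie1,Zie2}, and refers there to a companion paper for
cyclic $G$. For $n+1$ directions in general position over $\F_p$, she shows that the box factor of the
limit system is an abelian extension of the join of the invariant factors
\cite[Corollary 7.7]{Zie2}, and points out that this does not yet give an inverse theorem.
Proposition~\ref{span} is our version of that step.

Several methods are adapted from earlier work. We use Loeb spaces as in \cite{ES}.
Abelian extensions and their rank one modules come from \cite{HK,Sze}, and the pattern of
Lie approximation followed by stability comes from \cite{CS}.
The regularization of small cocycles on compact groups is due to Austin and Moore \cite{AM}.
Our constants are ineffective, and we do not treat subgroups that are not in general position.

\section{Homotopical Considerations}

We refer to \cite{May} for simplicial groups, the Dold--Kan and Eilenberg--Zilber theorems, and the
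classifying complex $\W$. Simplicial complexes are finite and ordered, and $X(L)$ denotes the set of
maps $L\to X$. For an abelian group $A$, the $m$-simplices of $C^p(A)$ and of $K(A,p)$ are
the $p$-cochains and the $p$-cocycles on $\Delta^m$. The simplicial group $C^p(A)$ is contractible.

\subsection{Simplicial Nilmanifolds}

Let $N=\G/\Lambda$. A \emph{refinement} $N^\natural\to N$ is a map of simplicial nilmanifolds induced
by a homomorphism $\Lambda^\natural\to\Lambda$ that is a trivial Kan fibration.

The exponential map is an isomorphism of simplicial spaces $\g\to\G$. Hence $\G(L)$ is
defined by rational linear equations, and it is the Mal'cev completion of $\Lambda(L)$.
Since $\G\to N$ is a principal $\Lambda$-bundle, $N$ is a connected Kan complex, and
$N(L)=\G(L)/\Lambda(L)$ for contractible $L$.

If $L\subset L'$ are contractible, restriction is surjective for both $\Lambda$ and $\G$.
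So every fibre of $N(L')\to N(L)$ is a compact homogeneous space of the kernel $\G(L',L)$.
A \emph{random extension} is a sample from its invariant probability measure.
Random extensions of Haar distributed maps are Haar distributed.
We write $CL$ for the cone on $L$, with the apex as last vertex.

\begin{lemma}\label{basic}\leavevmode
\begin{enumerate}[(i)]
\item Let $s$ be a simplex of a contractible complex $L$. A random extension from $L$ to $CL$ restricts to a
random extension from $s$ to $Cs$, and its apex is Haar distributed.
\item If $N$ has height at most $j$, and $L\subset\Delta^m$ is contractible and contains all faces of
dimension less than $j$, then $N_m\to N(L)$ is a homeomorphism.
\item For $j\ge1$ there is a quotient $\overline N$ of $N$ of height at most $j$ such that any two
$j$-simplices with the same image are the $0$-th faces of two $(j+1)$-simplices
whose other faces agree.
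\end{enumerate}
\end{lemma}

\begin{proof}
ad (i). The complex $L\cup Cs$ is contractible, so $\G(CL,L)\to\G(Cs,s)$ is surjective.
If $s$ is a vertex, evaluation at the apex maps $\G(Cs,s)$ onto $\G_0$, because $\pi_0\G=1$.

ad (ii). The Lie algebra of $\G(\Delta^m,L)$ is the space of chain maps from $C_*(\Delta^m,L)$ to the
Moore complex of $\g$. The source is acyclic and vanishes below degree $j$, and the target vanishes
above degree $j$. So this space is zero.

ad (iii). Let $\mathfrak b=d_0\big(\bigcap_{i\ge1}\ker d_i\big)\subset\g_j$, a rational ideal.
The elements of $\g_m$ all of whose pullbacks along maps $[j]\to[m]$ lie in $\mathfrak b$ form a rational
simplicial ideal. It equals $\mathfrak b$ in degree $j$ and contains the Moore complex in higher degrees.
Divide by the corresponding normal subgroup. The fibres in degree $j$ are the orbits of $\exp\mathfrak b$.
For $x\in N_j$ and $g\in\G_{j+1}$ with $d_ig=1$ for $i\ge1$, the simplices $s_0x$ and $g\cdot s_0x$
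have the required property.
\end{proof}

\subsection{Small Cocycles}

For a finite group $H$ acting freely on a finite set $V$, let $B_HV$ have $V^{m+1}/H$ as its set of
$m$-simplices, with the uniform measure. Here a random extension chooses the new vertices independently
and uniformly, and Lemma~\ref{basic}(i) holds trivially.

Let $X$ be $B_HV$ or a simplicial nilmanifold. Let $A$ be a finite product of copies of $\R$, $\T$ and
groups $\frac1m\Z/\Z$, the last with the discrete metric. A \emph{cochain} is an everywhere defined
Borel map $\alpha\colon X_p\to A$. We put $\delta\alpha=\sum(-1)^i\alpha\circ d_i$ and
$\|\alpha\|=\min\{\varepsilon:\mathbb P(|\alpha|>\varepsilon)\le\varepsilon\}$.

\begin{lemma}\label{small}
For $p\ge1$ there is $C=C(p,A)$, independent of $X$, such that every $p$-cocycle $\alpha$ with
$\|\alpha\|<1/C$ equals $\delta\eta$ for some $\eta$ with $\|\eta\|\le C\|\alpha\|$.
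\end{lemma}

\begin{proof}
We treat the factors of $A$ separately. Put $\varepsilon=\|\alpha\|$.
For a simplex $y$ of dimension at most $p$, let $\beta(y)$ be the probability that
$|\alpha|>\varepsilon$ on the $p$-simplex obtained from $y$ by successive random cones.
Its mean in each dimension is $\beta(\emptyset):=\mathbb P(|\alpha|>\varepsilon)\le\varepsilon$.

Let $L_m$ have the vertices $0,\dots,m$, followed by symbols $b_\tau$ for $\emptyset\ne\tau\subset[m]$, and the simplices
\[
 \sigma\cup\{b_{\tau_1},\dots,b_{\tau_k}\},\qquad \sigma\subset\tau_1\subsetneq\dots\subsetneq\tau_k .
\]
It triangulates a prism with bottom $\Delta^m$ and with the barycentric subdivision as top.
The sides are $m+1$ copies of $L_{m-1}$. Moreover $L_m$ is the cone, with apex $b_{[m]}$, on the
contractible union $L_m^-$ of bottom and sides.

We construct Borel maps $r_m\colon X_m\to X(L_m)$ for $m\le p$ such that $r_m(x)$ is $x$ on the bottom and
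$r_{m-1}(d_ix)$ on the $i$-th side. For a random extension of these data to the cone,
Lemma~\ref{basic}(i) gives $\E\beta(Cs)=\beta(s)$ for every simplex $s$ of $L_m^-$ of dimension less than $p$,
including the empty one. By Markov's inequality there is $M=M(p)$ such that, with probability at least $1/2$,
we have $\beta(Cs)\le M\beta(s)$ for all these $s$. We select such an extension in a Borel way
\cite[Corollary 18.7]{Kec}. By induction, the simplices of dimension at most $p$ in $r_m(x)$ satisfy
\begin{equation}\label{markov}
 \beta(\sigma\cup\{b_{\tau_1},\dots,b_{\tau_k}\})\le M^{p+1}\beta(x|_\sigma).
\end{equation}

Let $\eta_1(y)$ be the value of $\alpha$ on the suitably oriented fundamental chain of the prism
$r_{p-1}(y)$. Averaging \eqref{markov} gives $\|\eta_1\|=O_p(\varepsilon)$.
Since $\alpha$ is a cocycle, $(\alpha-\delta\eta_1)(x)$ is the value of $\alpha$ on the top of $r_p(x)$.
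If $M^{p+1}\varepsilon<1$, then \eqref{markov} with $\sigma=\emptyset$ gives $|\alpha|\le\varepsilon$ on
every $p$-simplex of the top. Thus $|\alpha-\delta\eta_1|\le(p+1)!\,\varepsilon$ everywhere.

For finite $A$ and small $\varepsilon$, this remainder vanishes. Otherwise it lifts to a real cocycle $\alpha'$
with the same bound. Then $\alpha'=\delta\eta_2$, where $\eta_2(y)$ is $(-1)^p$ times the mean of $\alpha'$
on a random cone over $y$.
\end{proof}

In particular, a cochain with small coboundary is close to a cocycle.

\subsection{Realizing Cocycles}

We write $H^*(N;A)$ for the cohomology of Borel cochains.

\begin{lemma}\label{coh}
For $D=\Z$ or $\Z/m$ there is a natural ring isomorphism $H^*(N;D)\cong H^*(\W\Lambda;D)$.
For $p\ge1$ the Bockstein map $H^p(N;\T)\to H^{p+1}(N;\Z)$ is bijective.
\end{lemma}

\begin{proof}
The Borel cohomology of a Lie group with discrete coefficients is that of its classifying space
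(\cite{Wig}, \cite[Theorem E]{AM}). For a real vector group it is therefore that of a point.
Since $\pi_0\g=0$, Dold--Kan gives a linear homotopy equivalence between $\g$ and the diagonal of the
termwise nerve of a simplicial vector space with finite-dimensional terms.
By Eilenberg--Zilber, $\G\cong\g$ has the Borel $D$-cohomology of a point.

Consider the bisimplicial space $(a,b)\mapsto\G_a\times\Lambda_a^b$. For fixed $a$ it is the \v Cech nerve of
$\G_a\to N_a$, a map with a Borel section. So its projection to $N$ is an isomorphism in cohomology.
For fixed $b$ the projection $\G\times\Lambda^b\to\Lambda^b$ is an isomorphism in cohomology, by the first paragraph
and Eilenberg--Zilber. The diagonal of $(a,b)\mapsto\Lambda_a^b$ is naturally equivalent to $\W\Lambda$, which proves
the first claim.

Small multiples of a real cocycle satisfy the hypothesis of Lemma~\ref{small}.
Hence $H^p(N;\R)=0$ for $p\ge1$, which proves the second claim.
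\end{proof}

We use Curtis's theorem \cite{Cur} in the following form. If $F$ is a connected free simplicial group and
$R$ is given, then the term $\gamma_rF$ of the lower central series is $R$-connected for all large $r$.

\begin{lemma}\label{curtis}
Let $E$ be a simplicial abelian group with bounded Moore complex such that $\W E$ is a $K(D,q)$, with
fundamental class $\iota$. For every $c\in H^q(\W\Lambda;D)$ there are a refinement $N^\natural\to N$ and a
homomorphism $h\colon\Lambda^\natural\to E$ such that $h^*\iota$ is the pullback of $c$.
\end{lemma}

\begin{proof}
Let $F$ be the Kan loop group of $\W\Lambda$. The counit $F\to\Lambda$ is a surjective weak equivalence.
By adjunction, $c$ is induced by a homomorphism $F\to E$.
Fix $R>q+2$ such that $E$ is $R$-coskeletal. For large $r$ both homomorphisms factor through
$Q=F/\gamma_rF$, and by Curtis's theorem $Q\to\Lambda$ has the lifting property for
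$\partial\Delta^m\subset\Delta^m$, $m\le R$.

Construct a trivial fibration $\Lambda^\natural\to\Lambda$ by attaching free cells in the variety of nilpotent groups of class less than $r$.
In degree $m$, attach one cell for each generator of
$\Lambda_m\times_{\Lambda(\partial\Delta^m)}\Lambda^\natural(\partial\Delta^m)$.
Finitely many suffice, since subgroups of finitely generated nilpotent groups are finitely generated.
The terms of $\Lambda^\natural$ are free nilpotent, hence torsion-free.

The $R$-skeleton of $\Lambda^\natural$ lifts to $Q$ cell by cell, and so maps to $E$.
This map extends to $h\colon\Lambda^\natural\to E$ because $E$ is $R$-coskeletal.
The required equality holds on $Q$, hence on the $R$-skeleton, which detects cohomology in degree $q$.
\end{proof}

For a $(j+1)$-cocycle $\kappa$ on $N$ with compact coefficients $A$, let $N[\kappa]$ have as $m$-simplices the
pairs $(x,y)\in N_m\times C^j(A)_m$ with $\delta y=\kappa(x)$ on every $(j+1)$-face.
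In its natural measure $x$ is Haar distributed, and the values of $y$ on the faces through the vertex $0$ are
independent and uniform.

\begin{proposition}\label{realize}
Let $j\ge1$, and let $A$ be a finite product of circles and, if $j\ge2$, of finite cyclic groups.
For every cocycle $\kappa\colon N_{j+1}\to A$ there are a refinement $N^\natural\to N$, a cocycle
$\kappa'=\kappa-\delta s$ on $N^\natural$, a simplicial nilmanifold $N'$, and a Borel bijection
$N^\natural[\kappa']\to N'$ preserving faces and measures.
Both $\kappa'$ and the bijection are continuous at all points over a conull set of simplices of $N^\natural$.
If $A$ is a torus, $\kappa'$ is continuous.
\end{proposition}

\begin{proof}
By refining successively and taking fibre products, it suffices to treat a single factor.

Let $A=\T$ and $E=K(\Z,j+1)$. Up to a constant coboundary, a $(j+1)$-cocycle on $E\otimes\T=K(\T,j+1)$ is a
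Borel homomorphism $\T\to\T$. So the identity generates $H^{j+1}(E\otimes\T;\T)$, and under Lemma~\ref{coh} it
corresponds to a fundamental class of $\W E$.
Lemmas~\ref{coh} and~\ref{curtis} give a refinement and a homomorphism $\Lambda^\natural\to E$ whose induced cocycle
$\kappa'\colon N^\natural_{j+1}\to\T$ is cohomologous to $\kappa$.
Then $N^\natural[\kappa']$ is the simplicial nilmanifold with lattice $\Lambda^\natural\times_EC^j(\Z)$.
This lattice is connected, because the kernel $K(\Z,j)$ of $\delta\colon C^j(\Z)\to E$ is connected.

Let $A=\frac1m\Z/\Z$ and
\[
 E=\{(\alpha,\beta)\in K(\Z,j+1)\times C^j(\Z):m\alpha=\delta\beta\}.
\]
Reducing $\beta$ modulo $m$ is a weak equivalence $E\to K(\Z/m,j)$.
Let $\varsigma\colon\T\to\T$ be a section of multiplication by $m$ with $\varsigma(0)=0$, continuous away from $1/2$.
The $A$-valued cocycle $\alpha-\delta\varsigma\beta$ on $E\otimes\T$ restricts to the fundamental class of
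$\{\beta=0\}=K(A,j+1)$. So it generates $H^{j+1}(E\otimes\T;A)\cong\Z/m$.
As before, we obtain a refinement $N^\flat$ and a homomorphism $(\alpha,\beta)\colon\Lambda^\flat\to E$ such that
$\kappa'=\alpha-\delta\varsigma\beta$ is cohomologous to $\kappa$.

The homomorphism $C^j(\Z)\times C^{j-1}(\Z)\to E$, $(u,z)\mapsto(\delta u,mu-\delta z)$, is surjective.
Its kernel is a $K(\Z/m,j-1)$, which is connected since $j\ge2$. Hence
\[
 N'=\{(x,u,z)\in N^\flat\times C^j(\T)\times C^{j-1}(\T):\delta u=\alpha(x),\ mu-\delta z=\beta(x)\}
\]
is a simplicial nilmanifold. Put $N^\natural=N^\flat\times C^{j-1}(\T)$. The bijection is given by
$u=y+\varsigma\beta(x)+\delta\varsigma z$. It translates the fibres over $N^\natural$, so it preserves the measures.
The continuity claims hold because each coordinate of $\beta$ and $z$ is either zero or uniformly distributed.
\end{proof}

\section{Measure-Theoretic Considerations}

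Let $G$ be an ultraproduct of finite groups, acting freely on an ultraproduct $V$ of finite sets with infinitely many
orbits. The letter $H$ denotes an internal subgroup of finite index.
For finite ordered sets $I$ we equip $V^I$ with its Loeb measure and work modulo null sets.
We freely use Fubini's theorem and the existence of internal lifts of measurable functions \cite{ES}.

\subsection{Horn Filling}

For $s\subset I$, let $\cB_s$ be the Loeb $\sigma$-algebra of the coordinates in $s$, and let $\cI_s$ be its
$H$-invariant part. Fix $j\ge0$, and call the subsets $\tau$ of size $j+1$ \emph{faces}. Put
\[
 \cC_\tau=\bigvee_{i\in\tau}\cB_{\tau-i},\qquad \cK_\tau=\cC_\tau\cap\cI_\tau,\qquad
 \cL_\tau=\bigvee_{i\in\tau}\cI_{\tau-i},
\]
as well as $\cL=\bigvee_\tau\cL_\tau$ and $\cL^+=\cL\vee\bigvee_{|s|<j}\cB_s$.
On $V^{j+1}$ we omit the index $\tau$. When $H$ shrinks, $\cI$, $\cK$ and $\cL$ grow.

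A bounded function on $V^\tau$ is \emph{uniform} if its box norm vanishes, or equivalently if it is orthogonal to
$\cC_\tau$. It is then orthogonal on $V^I$ to $\bigvee_{i\in\tau}\cB_{I-i}$.
Let $P$ be the average over $H$. It preserves every join of algebras $\cB_s$, so it commutes with the
conditional expectations onto them. Thus each bounded invariant function on $V^\tau$ is the sum of a bounded
$\cK_\tau$-measurable function and a uniform one.

\begin{lemma}\label{cone}
If $s_1,\dots,s_r$ contain a common vertex, then $P$ maps $L^2(\bigvee\cB_{s_l})$ into $L^2(\bigvee\cI_{s_l})$.
\end{lemma}

\begin{proof}
Call the vertex $0$, and let $t\colon V\to H$ be internal and equivariant. For bounded internal $g_l$ on $V^{s_l}$,
\[
 P\Big(\prod_l g_l\Big)(v)=\E_{h\in H}\prod_l g_l\big(h\,t(v_0)^{-1}v_{s_l}\big).
\]
For fixed $h$ each factor is invariant, and Fubini's theorem gives the claim.
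\end{proof}

\begin{lemma}\label{horn}
Let $j\ge1$.
\begin{enumerate}[(i)]
\item If $\tau$ runs over the faces through a vertex $0$ and $f_\tau\in L^\infty(\cI_\tau)$, then
$\E(\prod f_\tau\mid\cL^+)=\prod\E(f_\tau\mid\cL_\tau)$.
\item If $w\notin\tau$, then $\cK_\tau\subset\bigvee_{i\in\tau}\cK_{\tau-i+w}$.
\end{enumerate}
\end{lemma}

\begin{proof}
ad (i). It suffices to show that the product is orthogonal to $\cL^+$ if $\E(f_\tau\mid\cL_\tau)=0$ for one $\tau$.
Test against a product of generators of $\cL^+$, and fix the variables outside $\tau$.
Apart from $f_\tau$, every factor is then measurable for $\cL_\tau$ or for some $\cB_s$ with $0\in s\subsetneq\tau$.
We may apply $P$ to the product of the latter factors, and by Lemma~\ref{cone} the result is $\cL_\tau$-measurable.
So the integral vanishes.

ad (ii). Let $f\in L^\infty(\cK_\tau)$, and let $f'$ be $f$ minus its projection onto the right-hand side.
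By Lemma~\ref{cone}, $f'$ lies in the closed span of products $\prod_i g_i$ with $g_i\in L^\infty(\cI_{\tau-i+w})$.
It is orthogonal to such a product if every $g_i$ is $\cK_{\tau-i+w}$-measurable.
It is also orthogonal to it if some $g_i$ is uniform, because $f'$ and the other factors are measurable for
$\bigvee_{l\in\tau-i+w}\cB_{I-l}$. Hence $f'=0$.
\end{proof}

\subsection{Phases}

\begin{definition}
Let $j\ge1$. A \emph{phase} is a measurable $\phi\colon V^{j+1}\to\T$ such that, for some $H$, $\phi$ is $H$-invariant and $\delta\phi$
is $\cL$-measurable. It is \emph{trivial} if $\phi$ itself is $\cL$-measurable for some $H$.
\end{definition}

\begin{lemma}\label{zeroone}
If $\phi$ is $H$-invariant and $\delta\phi$ is $\cL$-measurable, then $\phi$ is $\cL$-measurable or $\E(e(\phi)\mid\cL)=0$.
\end{lemma}

\begin{proof}
Put $m=|\E(e(\phi)\mid\cL)|$. Any $j+1$ faces of a set of size $j+2$ share a vertex. So Lemma~\ref{horn}(i) gives
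$m\circ d_i=\prod_{l\ne i}m\circ d_l$ for every $i$. Hence all $m\circ d_i$ coincide and take only the values $0$ and $1$.
Thus $m$ is unchanged when one coordinate is resampled, and it is constant.
\end{proof}

The next lemma isolates the algebra behind Lemma~\ref{horn}. Let $|I|\ge j+3$.
Consider standard Borel random variables $X_\tau$ with laws $\mu_\tau$, indexed by the faces of $I$, such that
\begin{enumerate}[(a)]
\item the variables on the faces through any one vertex are independent,
\item if $|\rho|=j+2$, each $X_\tau$ with $\tau\subset\rho$ is almost surely a function of the other $j+1$.
\end{enumerate}
A \emph{character} on $J\subset I$ is a family of measurable $\T$-valued functions $\chi_\tau$, $\tau\subset J$, each taken modulo
constants, such that $\sum_i(-1)^i\chi_{d_i\rho}(X_{d_i\rho})$ is almost surely constant for all $\rho\subset J$ of size $j+2$.

\begin{lemma}\label{latin}
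Let $j\ge2$ and $|J|\ge j+2$. Every character on $J$ extends uniquely to $I$. For each $\tau\subset J$, the functions $e(\chi_\tau)$
form an orthonormal basis of $L^2(\mu_\tau)$ indexed by the characters.
\end{lemma}

\begin{proof}
\emph{Uniqueness.} If $\chi_\tau$ is constant and $\tau\subset\rho$, then by (a) so are the components on the other faces of $\rho$.
Thus a character is determined by any one component.

\emph{Extension.} Let $w\notin J$. By (b), $X_\tau$ is a function of the variables $X_{s+w}$ with $s\subset\tau$ and $|s|=j$, and all
variables $X_{s+w}$ are independent. Two different such subsets of $\tau$ lie in no other common face.
Taking second differences in the equation for some $\rho\supset\tau$ therefore shows that all mixed second differences of
$\chi_\tau(X_\tau)$ vanish. So
\[
 \chi_\tau(X_\tau)=\sum_i(-1)^i\psi_{\tau,d_i\tau}(X_{d_i\tau+w}).
\]
Each $s\subset\rho$ occurs twice in the equation for $\rho$, with opposite signs. Hence $\psi_{\tau,s}$ does not depend on $\tau$
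modulo constants. With the sign dictated by the position of $w$, these functions extend $\chi$ to $J+w$.

\emph{Symmetries.} Fix $\rho$ of size $j+2$, and write $y_i=X_{\rho-i}$, with law $\mu_i$. For distinct $a,b\in\rho$, let $\Gamma_{ab}$
be the group of pairs of automorphisms of $\mu_a$ and $\mu_b$ which, applied to $y_a$ and $y_b$, preserve the joint law of
$(y_i)_{i\in\rho}$. We construct a random $T\in\Gamma_{ab}$, independent of $y_a$, such that
\begin{equation}\label{trans}
 (y_a,Ty_a)\ \text{has law}\ \mu_a\otimes\mu_a .
\end{equation}
Choose $c\in\rho-a-b$ and $w\notin\rho$. For distinct $i,l\in\rho-c$, put $z_{il}=X_{\rho+w-i-l}$ and $y_i'=X_{\rho+w-i-c}$.
The variables $y_i$ with $i\ne c$ and $z_{il}$ are independent.
By (a) and (b) for $\rho+w-i$, we have $y'_i=r_i(y_i;(z_{il})_l)$, where $r_i(\,\cdot\,;z)$ is an isomorphism of probability spaces
for almost every $z$. Moreover $y_c=q((y_i)_{i\ne c})=q'((y'_i)_{i\ne c})$ for fixed functions $q,q'$.
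Let $\tilde z$ arise from $z$ by resampling $z_{ab}$. The maps $r_i(\,\cdot\,;\tilde z)^{-1}r_i(\,\cdot\,;z)$ jointly preserve $q$ and are
trivial for $i\ne a,b$, so they define $T\in\Gamma_{ab}$.
Given $y_a'$ and $(z_{al})_{l\ne b}$, the variables $y_a$ and $Ty_a$ are independent and equally distributed.
Their conditional law is $\mu_a$, by (a) at the vertex $b$. This proves \eqref{trans}.
In particular, $\Gamma_{ab}$ is ergodic on $\mu_a$ and, by symmetry, on $\mu_b$.

\emph{The basis.} For $b\ne b'$, a commutator of elements of $\Gamma_{ab}$ and $\Gamma_{ab'}$ moves only $y_a$, so it is trivial by (b).
Thus we have $j+1\ge3$ pairwise commuting ergodic groups acting on $\mu_a$.
By \eqref{trans}, the operators $g\mapsto\E_T[h(T)\,g\circ T]$ with bounded $h$ have bounded integral kernels, and they annihilate no common
nonzero vector. They commute with $\Gamma_{ab'}$. Hence $L^2(\mu_a)$ is spanned by finite-dimensional
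$\Gamma_{ab'}$-invariant subspaces, and the closure $K_{b'}$ of this group in $\operatorname{Aut}(\mu_a)$ is compact.

The ergodic action of the compact group $\prod_bK_b$ is isomorphic to one on a homogeneous space \cite{Mac}, on which each $K_b$ is
transitive. Elements of $K_b$ and $K_{b'}$ that agree at one point are equal, since both commute with a third transitive group.
So all $K_b$ equal one compact abelian group acting simply transitively. Its characters form an orthonormal basis of $L^2(\mu_a)$.

Let $g$ belong to this basis. As a function of the independent variables $(y_b)_{b\ne a}$, the variable $g(y_a)$ is an eigenfunction of
each $\Gamma_{ab}$ acting on $y_b$. By ergodicity, $g(y_a)=\prod_bg_b(y_b)$ with $|g_b|=1$, so $g$ is a component of a character on $\rho$.
Conversely, given such an identity, $g(Ty_a)/g(y_a)=g_b(Ty_b)/g_b(y_b)$ is constant for each $T\in\Gamma_{ab}$ by independence.
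So $g$ belongs to the basis, up to a scalar.
\end{proof}

\begin{proposition}\label{span}
Let $j\ge1$. Every $f\in L^\infty(\cK)$ is an $L^2$-limit of finite sums $\sum c_le(\phi_l)$, where the $\phi_l$ are phases and the $c_l$
are bounded and $\cL$-measurable for a smaller subgroup. For $j=1$ the phases can be taken from a group that is
torsion-free modulo trivial phases.
\end{proposition}

\begin{proof}
Let $j=1$. It suffices to treat $f=P(a\otimes b)$ with internal $|a|,|b|\le1$.
In each finite factor this is an equivariant kernel of trace norm at most $1$.
Its singular values below $\varepsilon$ contribute at most $\sqrt\varepsilon$ in $L^2$. At most $1/\varepsilon$ others remain, and their
unit singular vectors are bounded by $1/\varepsilon$. By Jordan's theorem, a subgroup $H'$ of index $O_\varepsilon(1)$ acts on their
span by commuting matrices. Diagonalizing, we obtain a sum of the required form, with
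$\phi_l(v)=\chi_l(t(v_0))-\chi_l(t(v_1))$ for internal characters $\chi_l$ of $H'$ and an equivariant $t\colon V\to H'$.
If a nonzero multiple $m\phi$ of such a phase is trivial, then $m\chi$ vanishes on an internal subgroup of finite index.
So does $\chi$, and then $\phi$ is trivial.

Let $j\ge2$. Applying Lemma~\ref{horn}(ii) countably often, we find a $\cK$-measurable $X\colon V^{j+1}\to[0,1]^{\mathbb N}$ such that $f$ is
a function of $X$, and each $X\circ d_i$ on $V^{j+2}$ is a Borel function of the others.
Let $\mu_v$ be the conditional law of $X$ given $\cL$. For $u\in V^I$, let $\nu_u$ be the conditional law of $(X(u_\tau))_\tau$ given $\cL^+$.
By Lemma~\ref{horn}(i), $\nu_u$ satisfies (a) and (b), and it is a Borel function of the $\mu_{u_\tau}$.
We encode a function $\chi$ modulo constants by the measure $e(\chi(x)-\chi(x'))\,d\mu(x)\,d\mu(x')$.
Being a character is then a Borel condition. So the unique extensions of Lemma~\ref{latin} are Borel functions of the data,
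and representatives can be chosen in a Borel way.

Call a measurable assignment $v\mapsto\chi_v$ \emph{parallel} if $(\chi_{d_iu})_i$ is a character of $\nu_u$ for almost all $u\in V^{j+2}$.
The set on which two parallel assignments agree is invariant under resampling a coordinate, so it is null or conull.
Fix a typical $w\in V^{j+2}$. Each character of $\nu_w$ extends to $\nu_{(w,v)}$, and its component at $v$ defines a parallel
$\cL^+$-measurable assignment. By Lemma~\ref{latin}, these countably many assignments exhaust the components of characters at almost
every $v$. Hence there are no other parallel assignments.

The group $H$ acts on this countable set. By Fubini's theorem, each stabilizer $H'$ is measurable and of positive measure.
It equals $SS^{-1}$ for any internal $S\subset H'$ of more than half its measure, so it is internal and of finite index.
By Lemma~\ref{cone}, an $H'$-invariant $\cL^+$-measurable function on $V^{j+1}$ is $\cL$-measurable for $H'$.
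Therefore $\phi(v)=\chi_v(X(v))$ is a phase. Expanding $f$ in the bases $(e(\chi_v))_\chi$ of the spaces $L^2(\mu_v)$ proves the claim.
\end{proof}

\section{Proof of the Main Theorems}

Fix $n$ and keep the setting of the previous section.

\begin{definition}
A \emph{model} consists of a subgroup $H$, a simplicial nilmanifold $N$, and an ultraproduct of face-preserving maps
$\Phi\colon B_HV\to N$ whose standard part is Haar distributed on $(n+2)$-simplices.
We also write $\Phi$ for the standard part.
\end{definition}

\begin{lemma}\label{lift}\leavevmode
\begin{enumerate}[(i)]
\item For compact $A$, Lemma~\ref{small} holds for $H$-invariant measurable cochains on $V^{p+1}$, with equalities almost everywhere.
\item Let $\Phi$ be a model, $N^\natural\to N$ a refinement, and $Y$ a measurable map from $V^{n+3}$ to a compact metric space.
Then $\Phi$ lifts to a model $\Phi^\natural$ which, conditionally on $(Y,\Phi)$, is uniform on the fibre of $N^\natural_{n+2}\to N_{n+2}$.
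\end{enumerate}
\end{lemma}

\begin{proof}
ad (i). An invariant internal lift of the cocycle has infinitesimal coboundary.
Apply Lemma~\ref{small} once to correct it to an exact cocycle, and then again to that cocycle.

ad (ii). The kernel of $\Lambda^\natural\to\Lambda$ is a contractible Kan complex, hence so are its completion $\mathbb M$ and the fibre of
$N^\natural\to N$. So in each finite factor $\Phi$ has a lift $\Phi_0$.
Let $\Gamma$ be the nilpotent Lie group of face-preserving maps from the $(n+2)$-skeleton of $B_HV$ to $\mathbb M$.
Each $\gamma\in\Gamma$ extends to all of $B_HV$ and gives another lift $\gamma\Phi_0$.

With probability $1-o(1)$, all vertices of two random $(n+2)$-simplices lie in distinct orbits. Evaluation at these simplices then maps
$\Gamma$ onto $\mathbb M_{n+2}^2$. If $\gamma$ is uniform in a large F\o lner set, the two values of $\gamma\Phi_0$ are therefore arbitrarily close
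in law to independent uniform points of their fibres.
Let $F$ be continuous with fibre average $\overline F$, and let $w$ be a bounded weight. Expanding the square gives
\[
 \E_\gamma\big|\E_v\,w(v)\big(F(\gamma\Phi_0(v))-\overline F(\Phi(v))\big)\big|^2=o(1).
\]
A diagonal choice of $\gamma$ handles countably many pairs $(F,w)$, which suffices.
\end{proof}

\begin{proposition}\label{model}
Let $0\le j\le n$ and $\varepsilon>0$, and let $f_1,\dots,f_r$ be bounded measurable $H$-invariant functions on $V^{j+1}$.
There are a model $\Phi$, for a smaller subgroup, and continuous functions $F_l$ on $N_j$ with $\|f_l-F_l\circ\Phi\|_2<\varepsilon$, where
\begin{enumerate}[(i)]
\item $N$ has height at most $j$, if all $f_l$ are $\cK$-measurable,
\item $N$ is the product of $C^j(\T)$ and a simplicial nilmanifold of height at most $j$, in general.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to find Borel $F_l$, since $\Phi$ is Haar distributed. For $j=0$, assertion (i) is trivial. We induct on $j$.

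\emph{From (i) to (ii).} We may assume that the $f_l$ are the indicators of an internal invariant partition.
Let $q_l$ be invariant internal lifts of $\E(f_l\mid\cK)$, nonnegative and with sum $1$.
At each point, cut $[0,1)$ into consecutive intervals of lengths $q_l$. Independently for each orbit in the $l$-th part,
choose $\xi$ uniformly in the $l$-th interval.

For $k\ne0$, the mean of $e(k\xi)$ over these choices has conditional expectation $\int_0^1e(kt)\,dt=0$ given $\cC$.
The deviation from this mean has infinitesimal expected box norm, because the corners of almost every box lie in distinct orbits.
So we can fix an internal invariant $\xi$ such that all $e(k\xi)$ with $k\ne0$ are uniform.
Each $f_l$ is a function of $\xi$ and the $q_l$.

Let $\Phi$ be a model given by (i) for the $q_l$. By Lemma~\ref{basic}(ii), $\Phi$ is determined by its values on $j$-simplices through one
fixed point of $V$, so it is measurable for $\bigvee_{|s|=j}\cB_s$. By uniformity, the values of $\xi$ on the faces of a simplex are
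independent, uniform and independent of $\Phi$. So $(\Phi,\xi)$ is the required model.

\emph{From (ii) for $j-1$ to (i) for $j$.} By Proposition~\ref{span}, we may assume that the $f_l$ are finite combinations of
exponentials of phases. Choose a basis of the group these phases generate modulo trivial ones.
From a basis element $\phi$ of order $m$, subtract an $\cL$-measurable $m$-th root of $m\phi$.
After shrinking $H$ we obtain $\phi\colon V^{j+1}\to A$, with $A$ as in Proposition~\ref{realize}, such that $\chi\circ\phi$ is a nontrivial phase for
every nonzero character $\chi$ of $A$, and
\[
 f_l=\sum_\chi c_{l,\chi}\,e(\chi\circ\phi)
\]
with finitely many $c_{l,\chi}\in L^\infty(\cL)$.

Let $\varepsilon'$ be small in terms of these data. By induction there is a model $\Phi\colon B_HV\to N$ such that the $c_{l,\chi}$ and $\delta\phi$
are $\varepsilon'$-close to Borel functions of $\Phi$. By Lemma~\ref{basic}(ii), simplices of $N$ are determined by their $(j-1)$-faces.
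In particular $\Phi$ is $\cL$-measurable. The cochain on $N$ approximating $\delta\phi$ has small coboundary, so Lemma~\ref{small} gives a
cocycle $\kappa$ on $N$ with $\|\kappa\circ\Phi-\delta\phi\|=O(\varepsilon')$. Here it is essential that the constant does not depend on $N$.

By Lemma~\ref{lift}(i), $\kappa\circ\Phi=\delta(\phi+\eta)$ with $\|\eta\|=O(\varepsilon')$.
Each coordinate of $\eta$ is a small phase, so it is $\cL$-measurable by Lemma~\ref{zeroone}.
Put $\phi'=\phi+\eta$. Then Lemma~\ref{zeroone} gives $\E(e(\chi\circ\phi')\mid\cL)=0$ for $\chi\ne0$.
By Lemma~\ref{horn}(i), the law of $(\Phi,\phi')$ is the natural measure on $N[\kappa]$.

Apply Proposition~\ref{realize} to $\kappa$. Lift $\Phi$ to $\Phi^\natural$ by Lemma~\ref{lift}(ii), with $Y$ the values of $\phi'$ on all faces.
For $y=\phi'-s\circ\Phi^\natural$, the pair $(\Phi^\natural,y)$ has the natural law on $N^\natural[\kappa']$.
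Let $y_1$ be an invariant internal lift of $y$. Since $\kappa'$ is almost everywhere continuous, the internal cocycle
$\kappa'\circ\Phi^\natural-\delta y_1$ is infinitesimal in $\|\cdot\|$. By Lemma~\ref{small}, an infinitesimal change of $y_1$ makes it vanish identically.
We obtain a model with values in $N'$.

Up to an error that tends to $0$ with $\varepsilon'$, each $f_l$ is a Borel function of $\Phi$ and $\phi'=y+s$, and hence a function on $N'_j$.
Two $(j+1)$-simplices of $N'$ that agree on all faces but the $0$-th have the same image in $N$.
As $\delta(y+s)=\kappa$, the values of $y+s$ on their $0$-th faces agree as well.
So our functions descend to the quotient of $N'$ given by Lemma~\ref{basic}(iii).
\end{proof}

It remains to pass from $B_HV$ to the nerve.

\begin{lemma}\label{homotopy}
Let $N$ have height at most $n$, let $F$ be continuous on $N_n$, and let $\varepsilon>0$. There are continuous $F_1,\dots,F_r$ on $N_n$
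with the following property. Let a finite group $H$ act freely on a finite set $V$, let $t\colon V\to H$ be equivariant, and let
$\Phi\colon B_HV\to N$ preserve faces. Then there are a simplicial map $\Phi'\colon BH\to N$ and invariant $|b_{l,i}|\le1$ with
\[
 \Big|F(\Phi(v))-\sum_lF_l(\Phi'(tv_0,\dots,tv_n))\prod_ib_{l,i}(d_iv)\Big|\le\varepsilon\quad\text{for all }v\in V^{n+1}.
\]
\end{lemma}

\begin{proof}
As semi-simplicial sets, $B_HV$ and $BH$ are disjoint subcomplexes of $B_H(V\sqcup H)$, and both inclusions are weak equivalences.
Let $\Phi'$ be any simplicial map in the homotopy class determined by $\Phi$. Since $N$ is a Kan complex, $\Phi$ and $\Phi'$ have a common
face-preserving extension $\Psi$ to $B_H(V\sqcup H)$.

In the $(2n+1)$-simplex $(v,tv)$, let $L$ be the union of the faces $tv$ and $(d_iv,d_itv)$ for $0\le i\le n$.
It deformation retracts onto $tv$ and contains all faces of dimension less than $n$.
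By Lemma~\ref{basic}(ii), $F(\Phi(v))$ is a fixed continuous function of $\Phi'(tv)$ and the simplices $\Psi(d_iv,d_itv)$.
Each of the latter is an invariant function of $d_iv$. Apply the Stone--Weierstrass theorem on the compact space $N(L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
A simplicial nilmanifold of height at most $n$ is determined by the terms of $\Lambda$ in degrees at most $n+1$.
So there are countably many, and we can enumerate pairs $(N,F)$ with $F$ in a countable dense set.
If the theorem fails, choose for each $k$ a counterexample for the first $k$ pairs and $c=1/k$.

Identify $V_i$ with $G\times V_i/G$, and put $V=G\times\prod_i(V_i/G)\times\{1,\dots,k\}$.
Pulling $f$ back along the projections $V\to V_i$ preserves its box norm.
In the ultraproduct $f$ is not uniform, so $\E(f\mid\cK)\ne0$.
Proposition~\ref{model}(i) with $j=n$ gives a model of height at most $n$ and a continuous $F$ with $\E f\,F(\Phi)\ne0$.

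Apply Lemma~\ref{homotopy} in the finite factors, with the $F_l$ in our dense set. For a set of $k$ in the ultrafilter, $f$ correlates with
one fixed term of the sum, and the correlation and the index of $H$ are bounded independently of $k$.
Finally, by averaging, fix the coordinates of each $v_i$ that are forgotten by $V\to V_i$. For large $k$ this contradicts the choice of $f$.

For the converse, apply Lemma~\ref{basic}(ii) to the horn at the first vertex of $(1,t_0v_0,\dots,t_nv_n)$.
It shows that $F(\Phi(tv))$ is a fixed continuous function of $n+1$ simplices, each depending only on one $d_iv$.
Stone--Weierstrass and the inequality $|\E f\prod b_i(d_iv)|\le\|f\|_\square$ give the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
On a proportion at least $\varepsilon^{2^{n+1}}/2$ of the cosets of $\sum U_i$, the norm of $f$ is at least $\varepsilon/2$.
We can treat these separately and add constants to $\phi$ to align the correlations. So assume $Z=\sum U_i$.
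The group $G=\{u\in\prod U_i:\sum u_i=0\}$ acts freely on each $U_i$. Apply Theorem~\ref{B} to $f(\sum u_i)$.
By convexity, we may assume $b_i=e(\beta_i)$.

\emph{Coordinates.} Let $A\subset N_n$ be the compact set of simplices all of whose faces are the identity coset.
By Lemma~\ref{basic}(ii), $A=\pi_nN$ and the group law given by horn filling is continuous.
As $n\ge2$, $A$ is a compact abelian group.
Let $\mathfrak w\subset\g_n$ be a linear complement of $\bigcap_i\ker d_i$.
For $g\in\G_n$ and a small closed ball $\mathfrak w_0\subset\mathfrak w$, consider the chart
\[
 \mathfrak w_0\times A\to N_n,\qquad(\xi,a)\mapsto g\exp(\xi)\,a .
\]
It is injective, since the $i$-th face of the image determines $d_i\xi$. Its image is a neighbourhood of $gA$, because
$\exp\bigcap_i\ker d_i$ preserves $A$. The set $gA$ is a full fibre of the boundary map $N_n\to N_{n-1}^{n+1}$.
By compactness, there is a finite partition of $N_{n-1}$ such that each cell $\{x:d_ix\in P_i\text{ for all }i\}$ lies in one chart.

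\emph{The coordinates solve the equation.} Take a box in $\prod U_i$ whose vertices $u^\omega$ are all mapped into one chart, with
coordinates $(\xi_\omega,a_\omega)$. The simplices $\Phi(tu^\omega)$ are the facets of a map $\gamma\colon\Sigma\to N$, where the $n$-sphere $\Sigma$ is the
boundary of the cross-polytope. This map is null-homotopic, since it extends over a $(2n+1)$-simplex.

The $\xi_\omega$ agree on common faces and so define a map $\xi\colon\Sigma\to\g$.
The sum $\sum(-1)^{|\omega|}\xi_\omega$ lies in $\mathfrak w$ and all its faces vanish, so it is zero.
It represents the homotopy class of $\xi$, so $\xi$ is null-homotopic. The map $\Sigma\to\Delta^n\to\G$ given by $g$ is null-homotopic as well.
Hence so is $(g\exp\xi)^{-1}\gamma\colon\Sigma\to N$. This map is constant on the $(n-1)$-skeleton and has facets $a_\omega$.
Therefore $\sum(-1)^{|\omega|}a_\omega=0$.

On each chart, approximate $F$ uniformly by a combination of characters of $\mathfrak w\times A$.
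One cell and one character retain a correlation bounded below in terms of $n$ and $\varepsilon$.
Adding $\sum\beta_i$ to this character gives (i) and (ii) on $\prod U_i$, for an $H$-invariant function $\phi'$ on $S'=\bigcap S_i'$.
Here $S'_i$ is $H$-invariant and does not depend on $u_i$.

\emph{Descent to $Z$.} Choose $G$-equivariant maps $U_i\to G/H$. Some product $W=\prod W_i$ of their fibres carries a fraction at least
$[G:H]^{-n-1}$ of the correlation. For $g\in G\setminus H$, the sets $W_i$ and $g_i+W_i$ are disjoint for every $i$.
So $\phi'$ descends to a function $\phi$ on the image $S$ of $S'\cap W$ in $Z$, and (ii) holds.
A cube in $S$ lifts to a box with one vertex in $W$. Adjacent vertices share a coordinate, so the whole box lies in $S'\cap W$, and (i) holds.

Let $S_i$ be the image of $\{u\in S_i':u_l\in W_l\text{ for }l\ne i\}$. If $u+g^{(i)}$ lies in this set for each $i$, with $g^{(i)}\in G$, then
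$g^{(i)}-g^{(l)}\in H$, because there is a third index. Hence $S=\bigcap S_i$.

For the converse, (i) and (ii) give $c\le\|f1_Se(\phi)\|=\|f1_S\|$ in the directional norm.
In the average defining $\|f1_S\|^{2^{n+1}}$, every factor other than $f(x+\sum h_i)$ omits some $h_i$, once $1_S$ is written as $\prod1_{S_i}$.
So this average is at most $\|f\|$.
\end{proof}

\section{Comparison with Polynomial Phases}

\begin{remark}
For $n=2$ and $G=\F_p^d$ with $p$ fixed, Theorem~\ref{B} gives back the bilinear phases of \cite{Zie2}.
The group $\pi_1N$ is a torus, so $H\to\pi_1N$ has a kernel $H'$ of bounded index.
On $BH'$, the map $\Phi$ is homotopic to one that is constant on the $1$-skeleton, that is, to a $2$-cocycle with values in $\pi_2N$.
The proof of Lemma~\ref{homotopy} allows us to use this map instead. Fourier expansion then gives a $\T$-valued $2$-cocycle on $H'$.
Up to a coboundary this is a bilinear form, which extends to $G$.
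\end{remark}

\begin{proof}[Proof of Proposition~\ref{C}]
Pass to an ultraproduct with $d\to\infty$. For $i\ge2$, let $\cM_i$ be the $\sigma$-algebra on $Z$ generated by the internal
$U_l$-invariant functions and the internal polynomials $Z\to\frac1p\Z/\Z$ of degree at most $i$.
Quadratic polynomials are sums of invariant functions, so they add nothing to $\cM_2$.
For $s<p$, a large $U^{s+1}$ norm implies correlation with a polynomial phase of degree at most $s$ \cite{TZ}.
So it suffices to show that $e(\Omega)$ is orthogonal to $\cM_i$ for $2\le i<p$.

We first show that $\Omega$ is not $\cM_2$-measurable. Otherwise apply Proposition~\ref{model}(ii) with $j=2$ and $n=3$, on a product $V$ of $G$ and
an infinite internal set. Together with Lemma~\ref{small}, it gives a model $\Phi$ and a cocycle $\kappa$ with $\|\Omega-\kappa\circ\Phi\|$ arbitrarily small.
By Proposition~\ref{realize} and Lemma~\ref{lift}(ii), and by approximating the cochain $s$ there by a continuous one, we may refine $N$ and take $\kappa$ continuous.
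In the finite factors, Lemma~\ref{small} then shows that $\Omega$ and $\kappa\circ\Phi$ are cohomologous on $H$.

The space $\W\Lambda$ is simply connected, $\pi_3$ is free abelian, and the higher homotopy groups vanish.
By the Serre spectral sequence, $H^4(\W\Lambda;\Z)$ is a quotient of $H^4(K(\pi_2,2);\Z)$, which is generated by products of classes of degree $2$.
By Lemma~\ref{coh}, the Bockstein class of $\Omega$ on $H$ is thus a sum of boundedly many products of elements of
$H^2(H;\Z)=\widehat H$. So it vanishes on a subspace of bounded codimension.
But on the line spanned by $h$ it is $\sum h_l^2$ times a generator, and subspaces on which this quadratic form vanishes have dimension
at most $d/2$. This is a contradiction.

Next, suppose that all differences $\theta(\cdot+a)-\theta$ of a function $\theta\colon Z\to\T$ are $\cM_i$-measurable.
Then $e(-\theta)\E(e(\theta)\mid\cM_i)$ is translation invariant, hence constant. So $e(\theta)$ is either $\cM_i$-measurable or orthogonal to $\cM_i$.
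This applies to $\Omega$, whose differences are sums of invariant functions by the cocycle identity.
In particular $e(\Omega)$ is orthogonal to $\cM_2$.

Suppose that $i<p$ is minimal such that $e(\Omega)$ is not orthogonal to $\cM_i$. Then $i\ge3$, and $e(\Omega-Q)$ is not orthogonal to
$\cM_{i-1}$ for some homogeneous polynomial $Q$ of degree $i$. By the previous paragraph, $\Omega-Q$ is $\cM_{i-1}$-measurable.
Dilate by a primitive root $\lambda$ modulo $p$. As $\Omega(\lambda\,\cdot)-\lambda^2\Omega$ is a coboundary,
$\lambda^2\Omega-\lambda^iQ$ is also $\cM_{i-1}$-measurable, and hence so is $(\lambda^i-\lambda^2)\Omega$.
Since $p\Omega=0$ and $0<i-2<p-1$, the function $\Omega$ is $\cM_{i-1}$-measurable. This contradicts the choice of $i$.
\end{proof}

\end{document}
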